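\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Corollary}[thm]{Corollary}
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}

\begin{document}

\title[Obstacle problems with general L\'evy measures]{The obstacle problem for nonlocal elliptic operators with general L\'evy measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the obstacle problem for the generator of a L\'evy process of order $2s$. The L\'evy measure must charge every half-space at every scale, but it may be singular, non-homogeneous and non-symmetric. We bound the modulus of continuity of the gradient of solutions by that of the half-space solutions, and we prove that the free boundary is $C^{1,\alpha}$ near regular points. In particular, the optimal $C^{1,s}$ estimate holds for every symmetric operator with symbol comparable to $|\xi|^{2s}$, for instance a sum of one-dimensional fractional Laplacians. The earlier theory required an even kernel with a density.
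\end{abstract}

\maketitle

\section{Introduction}

Let $\varphi\in C^{2,1}_c(\R^N)$. This paper concerns the obstacle problem
\begin{equation}\label{eq:obst}
\min\{-Lu,\ u-\varphi\}=0\quad\text{in }\R^N,\qquad u(x)\to0\quad\text{as }|x|\to\infty,
\end{equation}
which describes the optimal stopping of a L\'evy process with generator
\begin{equation}\label{eq:L}
Lu(x)=a\cdot\nabla u(x)+\int_{\R^N}\Big(u(x+y)-u(x)-\frac{y\cdot\nabla u(x)}{1+|y|^2}\Big)K(dy).
\end{equation}
The symbol $\Psi$ is defined by $L\exp(i\xi\cdot x)=-\Psi(\xi)\exp(i\xi\cdot x)$. We assume that, for some $s\in(0,1)$ and $\lambda,\Lambda>0$,
\begin{equation}\label{eq:ell}
|\Psi(\xi)|\le\Lambda|\xi|^{2s}\qquad\text{and}\qquad K(\{y\cdot e\ge r\})\ge\lambda r^{-2s}
\end{equation}
for all $\xi\in\R^N$, $e\in\mathbb S^{N-1}$ and $r>0$.

We call $L$ \emph{symmetric} if $K$ is even and $a=0$. In that case \eqref{eq:ell} just says that $\Psi(\xi)\asymp|\xi|^{2s}$. The model example is the process with independent stable coordinates,
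\begin{equation}\label{eq:cyl}
-L=(-\partial_{x_1}^2)^s+\dots+(-\partial_{x_N}^2)^s .
\end{equation}
The two basic questions on \eqref{eq:obst} are the optimal regularity of $u$ and the regularity of the free boundary $\partial\{u>\varphi\}$.

\subsection{Kernels with a density}
These questions have been answered in the following cases.
\begin{itemize}
\item[(a)] For $-L=(-\Delta)^s$, solutions are $C^{1,s}$ and the free boundary is $C^{1,\alpha}$ near regular points. This is due to Caffarelli, Salsa and Silvestre \cite{CSS}, after \cite{AC,Sil}.
\item[(b)] The same holds if $K$ is even, homogeneous and comparable to $|y|^{-N-2s}$, by Caffarelli, Ros-Oton and Serra \cite{CRS} and Figalli, Ros-Oton and Serra \cite{FRS}.
\item[(c)] Ros-Oton and Weidner weakened the last two assumptions, one at a time. They treated even homogeneous kernels with a density in $L^p(\mathbb S^{N-1})$, $p>N/(2s)$, in \cite{RW1}, and even non-homogeneous kernels comparable to $|y|^{-N-2s}$ in \cite{RW2}.
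\item[(d)] If $s=1/2$ and a drift is added in (b), the growth at a regular point depends on the normal, as shown by Fern\'andez-Real and Ros-Oton \cite{FR1}.
\end{itemize}
Chapter 4 of \cite{FR2} surveys this theory and its open problems. The classification of blow-ups in \cite{CRS} rests on a boundary Harnack inequality, whereas for \eqref{eq:cyl} even the interior Harnack inequality is false \cite{BC}. As far as we know, both questions have remained open for \eqref{eq:cyl}, for general symmetric operators of order $2s$, and for stable operators with non-even kernels.

\subsection{Our results}
We treat all these operators at once. By Lemma \ref{lem:basic}, the function $v=u-\varphi$ is bounded and satisfies, with $f=-L\varphi$ and $C_0=C\|\varphi\|_{C^{2,1}}$,
\begin{equation}\label{eq:v}
\begin{gathered}
v\ge0\ \text{ and }\ Lv\le f\ \text{ in }\R^N,\qquad Lv=f\ \text{ in }\{v>0\},\\
|\nabla v|\le C_0,\qquad D^2v\ge-C_0\,\mathrm{Id},\qquad|\nabla f|\le C_0 .
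\end{gathered}
\end{equation}
Our results hold for any bounded $v$ as in \eqref{eq:v}. We write $\Gamma=\partial\{v>0\}$.

\begin{thm}[$L$ symmetric]\label{thm:sym}
Let $L$ be symmetric, with $\lambda|\xi|^{2s}\le\Psi(\xi)\le\Lambda|\xi|^{2s}$, and let $v$ be as in \eqref{eq:v}. Then
\[[\nabla v]_{C^{0,s}(\R^N)}\le CC_0,\]
with $C=C(N,s,\lambda,\Lambda)$. At each $z\in\Gamma$, exactly one of the following alternatives holds, for all $0<\alpha<\min\{s,1-s\}$:
\begin{itemize}
\item[(i)] $\Gamma$ is a $C^{1,\alpha}$ graph near $z$, and $\sup_{B_r(z)}v\asymp r^{1+s}$ as $r\to0$;
\item[(ii)] $\sup_{B_r(z)}v\le C_\alpha C_0\,r^{1+s+\alpha}$ for all $r>0$.
\end{itemize}
\end{thm}

Without symmetry, $t^s$ has to be replaced by a function that need not resemble any power. Put $H_e=\{x\cdot e>0\}$ and $\sigma=\min\{1,2s\}$. A \emph{profile} of $L$ in the direction $e$ is a nondecreasing function $b=b_e$ on $\R$, zero on $(-\infty,0]$ and subadditive on $[0,\infty)$, with $b(1)=1$, such that $L[b(x\cdot e)]=0$ in $H_e$ and
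\begin{equation}\label{eq:scal}
C_*^{-1}R^{\gamma_-}\le\frac{b(Rt)}{b(t)}\le C_*R^{\gamma_+}\qquad(t>0,\ R\ge1)
\end{equation}
for some $C_*$ and $0<\gamma_-\le\gamma_+<\sigma$. We will see that there is exactly one profile in each direction, and that $C_*,\gamma_\pm$ can be chosen to depend only on $N,s,\lambda,\Lambda$.

\begin{thm}[$L$ general]\label{thm:main}
Let $L$ be as in \eqref{eq:L}-\eqref{eq:ell}, let $v$ be as in \eqref{eq:v}, and set $\omega(r)=\sup_eb_e(r)$. Then $v\in C^1(\R^N)$ and
\[|\nabla v(x)-\nabla v(y)|\le CC_0\,\omega(|x-y|),\]
with $C=C(N,s,\lambda,\Lambda)$. Let $C_*,\gamma_\pm$ be any constants for which \eqref{eq:scal} holds in all directions. At each $z\in\Gamma$, exactly one of the following holds.
\begin{itemize}
\item[(i)] Near $z$, the set $\{v>0\}$ is a $C^{1,\alpha}$ domain for all $\alpha<\sigma-\gamma_+$. If $\nu$ is its inner normal at $z$, there are $\kappa,\alpha'>0$ such that
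\[\nabla v(z+x)=\kappa\,b_\nu(x\cdot\nu)\,\nu+O\big(b_\nu(|x|)\,|x|^{\alpha'}\big)\qquad\text{as }x\to0.\]
\item[(ii)] For all $\beta\in(\gamma_+,\sigma)$ and $r>0$ we have $\sup_{B_r(z)}v\le C_\beta C_0\,r^{1+\beta}$.
\end{itemize}
\end{thm}

\begin{Corollary}[$L$ stable]\label{cor:stable}
If in addition $\Psi$ is positively homogeneous of degree $2s$, then Theorem \ref{thm:main} holds with
\[b_e(t)=t_+^{\gamma(e)},\qquad\gamma(e)=s+\tfrac1\pi\arg\Psi(e).\]
In particular $v\in C^{1,\gamma_L}(\R^N)$, where $\gamma_L=\min_e\gamma(e)$.
\end{Corollary}

For each such operator, the exponent $s$ or $\gamma_L$ is the best possible for \eqref{eq:v}; see Remark \ref{rem:sharp}. We make no claim on the size of the set of points of type (ii).

The ingredient that replaces the boundary Harnack inequality is the following.

\begin{thm}[Uniqueness]\label{thm:uniq}
Let $L$ be as in \eqref{eq:L}-\eqref{eq:ell}, let $\beta<\sigma$, and let $Z\subsetneq\R^N$ be a closed convex set containing an open cone. Let $w_1,w_2$ be continuous, with
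\[Lw_i=0\ \text{ in }\R^N\setminus Z,\qquad w_i=0\ \text{ in }Z,\qquad0\le w_i\le C(1+|x|)^\beta.\]
Then $w_1$ and $w_2$ are linearly dependent.
\end{thm}

Our starting point is the barrier method of Audrito and Ros-Oton \cite{AR} for the Dirichlet problem. They trade the exterior datum for a right-hand side by extending it smoothly. They then dominate that right-hand side with a strict supersolution, obtained by lowering the exponent of $(x\cdot e)_+^s$. For non-homogeneous kernels they send the exponent to zero, because an indicator function is a strict supersolution. None of this involves a Harnack inequality, and it survives for measures as in \eqref{eq:ell}. The indicator function gives $\gamma_->0$ (Lemma \ref{lem:profile}), and a concave function of the profile gives a barrier with the exact boundary rate (Lemma \ref{lem:barrier}).

Outside a convex set, this barrier shows that positive solutions are at least of order $d^{\gamma_+}$, where $d$ is the distance to the set. On the other hand, a subsolution supported in a layer of width $h$ is $O(h^\beta)$ for every $\beta<\sigma$. The gap between the two exponents drives an iteration that proves Theorem \ref{thm:uniq}. The iteration is a variant of the box method of Bass and Burdzy \cite{BB}; see also \cite{Bo,DS}. For the obstacle problem we then follow the blow-up scheme of \cite{CRS,FRS}. Non-explicit one-dimensional solutions were used for it in \cite{RW2}. Ours come from fluctuation theory, as do the barriers in \cite{BGR}.

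\begin{Remark}
Equations are understood in the sense of distributions. Thus \eqref{eq:obst} means that $u$ is continuous, $u\ge\varphi$, $Lu\le0$ in $\R^N$, and $Lu=0$ in $\{u>\varphi\}$.
\end{Remark}

Section \ref{sec:prel} contains the profiles and the barriers. Theorem \ref{thm:uniq} and its linear consequences are proved in Section \ref{sec:convex}, and the obstacle problem is treated in Section \ref{sec:main}.

\section{Preliminary results}\label{sec:prel}

Averaging $\operatorname{Re}\Psi$ over $B_{1/r}$ gives $K(\R^N\setminus B_r)\le Cr^{-2s}$. Hence $\int_{B_r}|y|^2K\le Cr^{2-2s}$ and $|a|\le C$, and there is $A_0\ge2$ such that
\begin{equation}\label{eq:jumps}
K\big(\{y\cdot e\ge r\}\cap B_{A_0r}\big)\ge\tfrac\lambda2r^{-2s}.
\end{equation}
Taking $A_0r=1/|\xi|$ we get $\operatorname{Re}\Psi(\xi)\ge c|\xi|^{2s}$. So the semigroup $P_t$ generated by $L$ has a density $p_t\le Ct^{-N/2s}$. When convenient we replace $(1+|y|^2)^{-1}$ in \eqref{eq:L} by $\chi_{B_1}$, which changes $a$ by a bounded vector.

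Define $L_r$ by $L_r[w(r\,\cdot)]=r^{2s}(Lw)(r\,\cdot)$. It satisfies \eqref{eq:ell} with the same constants. Any sequence of operators satisfying \eqref{eq:ell} has a subsequence with $a_j\to a$ and $K_j\to K$ vaguely in $\R^N\setminus\{0\}$, and we then write $L_j\to L$. By the bounds above, $L$ satisfies \eqref{eq:ell}, and $L_j^*\phi\to L^*\phi$ in $L^1((1+|x|)^\mu dx)$ for all $\phi\in C_c^\infty$ and $\mu<2s$. Therefore $L_jw_j\to Lw$ in distributions whenever $w_j\to w$ a.e.\ and $|w_j|\le C(1+|x|)^\mu$. We pass to subsequences without further notice.

We use the following classical fact; see \cite{Si}, \cite[Lemma 1]{CD} and \cite[Chapter VI]{Be}. Let $Y$ be a real L\'evy process that does not drift to $-\infty$ and enters $(-\infty,0)$ immediately. Let $b$ be the renewal function of its descending ladder height process, extended by zero to $(-\infty,0]$. Then $b$ is continuous and nondecreasing, and it is positive and subadditive on $(0,\infty)$. Moreover, for $x>0$ the process $b(x+Y_t)$, stopped when $x+Y_t$ leaves $(0,\infty)$, is a martingale.

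\begin{Lemma}\label{lem:profile}
Every $L$ as in \eqref{eq:L}-\eqref{eq:ell} has a profile in every direction, with $C_*,\gamma_\pm$ depending only on $s,\lambda,\Lambda$.
\end{Lemma}

\begin{proof}
The projection $Y$ of the process onto $e$ satisfies \eqref{eq:ell} in dimension one, so we may take $N=1$.

\step1 We have $\mathbb P(\pm Y_t>0)\ge c$ for all $t>0$. By scaling and reflection it suffices to treat $t=1$ and the sign $+$. Let $Y'$ be $Y$ with its jumps in $[R,\infty)$ removed. The bound on $|\Psi|$ gives $\mathbb P(Y_1'>-R)\ge1/2$ for a large fixed $R$. Independently, a jump in $[R,\infty)$ occurs before time $1$ with probability at least $1-\exp(-\lambda R^{-2s})$. This proves the claim.

Thus $Y$ does not drift to $-\infty$, and it enters $(-\infty,0)$ immediately by Blumenthal's zero-one law. We take $b$ as above, normalized by $b(1)=1$.

\step2 Let $T$ be the exit time of $1+Y$ from $(0,2)$. Dynkin's formula for a bump function gives $\mathbb ET\ge c$. By Fatou's lemma and the compensation formula,
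\[b(1)\ge\mathbb E\,b(1+Y_T)\ge\mathbb ET\int_{[2,\infty)}b\,dK .\]
By \eqref{eq:jumps} and scaling, for any $t>0$ the numbers $g_k=A_0^{-2sk}b(A_0^kt)$ satisfy $\sum_{j>k}g_j\le Cg_k$. Hence the tails of $\sum g_j$ decay geometrically, and
\[b(Rt)\le CR^\mu b(t)\qquad(R\ge1)\quad\text{for some }\mu<2s.\]
Let $b_\varepsilon$ be a mollification of $b$ at scale $\varepsilon$, and let $x>2\varepsilon$. Then $b_\varepsilon(x+Y_t)$ is a martingale until $|Y_t|\ge\varepsilon$, so $Lb_\varepsilon(x)=0$ by Dynkin's formula. Therefore $Lb=0$ in $(0,\infty)$.

\step3 For the lower bound in \eqref{eq:scal} it suffices to find $k=k(s,\lambda,\Lambda)$ with $b(2^kt)\ge2b(t)$ for all $t$. Suppose that for every $j$ this fails for $k=2j^2$ and some $L_j,b_j,t_j$. Splitting the range into $j$ blocks, we find $r_j$ with $b_j(2^jr_j)\le2^{1/j}b_j(2^{-j}r_j)$. Then $b_j(r_j\,\cdot)/b_j(r_j)\to\chi_{(0,\infty)}$. By Step 2, a limit operator satisfies $L\chi_{(0,\infty)}=0$ in $(0,\infty)$. But $L\chi_{(0,\infty)}(t)=-K((-\infty,-t])<0$.

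\step4 If $2s\le1$, take $\gamma_+=\mu$. If $2s>1$, it suffices to find $k$ with $b(2^kt)\le2^{k-1}b(t)$ for all $t$. The sequence $2^{-i}b(2^it)$ is nonincreasing in $i$. If there is no such $k$, the argument of Step 3 gives a nondecreasing subadditive limit with $b(2^i)=2^i$ for all $i\in\mathbb Z$. For dyadic rationals $0<t<2^i$ we then have $b(t)\le t$ and $2^i\le b(t)+b(2^i-t)$, so $b(t)=t_+$. Since $\Psi'(0)=0$, the limit operator annihilates linear functions. Thus $Lb(t)=\int(t+y)_-K(dy)>0$ for $t>0$, a contradiction.
\end{proof}

From now on we fix $C_*,\gamma_\pm$ and $\beta\in(\gamma_+,\sigma)$, and we put
\[Q(x)=\max\{1,|x|\}^\beta .\]
All functions to which $L$ is applied are bounded by some multiple of $Q$. We let $\cL$ be the class of operators as in \eqref{eq:L}-\eqref{eq:ell} having, in each direction, a profile with these constants. Profiles satisfy $b(t+h)-b(t)\le b(h)\le C_*h^{\gamma_-}$ for $0\le h\le1$, so $\cL$ is closed under limits. It is also closed under $L\mapsto L_r$, which changes $b$ into $b(r\,\cdot)/b(r)$. All operators below belong to $\cL$, and constants may depend on $N,s,\lambda,\Lambda,C_*,\gamma_\pm,\beta$.

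\begin{Lemma}\label{lem:mp}
Let $w$ be continuous.

(a) If $\{w>0\}$ is bounded and $Lw\ge0$ there, then $w\le0$.

(b) If $w\ge0$ in $\R^N$, $Lw\le0$ in $B_3$ and $w\ge1$ in $B_1$, then $w\ge c$ in $B_2$.
\end{Lemma}

\begin{proof}
(a) Suppose that $\emptyset\ne\{w>0\}\subset B_R$. For small $\varepsilon$, the mollification $w_\varepsilon$ has a positive maximum at a point $x$ of a fixed compact subset of $\{w>0\}$. There $0\le Lw_\varepsilon(x)\le-w_\varepsilon(x)K(\R^N\setminus B_{2R+1})<0$, which is absurd.

(b) Let $\phi=\exp(-k|x|^2)$ and $1\le|x|\le3$. The quantity
\[\exp(-2kx\cdot y-k|y|^2)-1+2kx\cdot y\]
is always at least $-k|y|^2$. On the set in \eqref{eq:jumps}, with $e=-x/|x|$ and $r=A_0^{-2}$, it is at least $\exp(kr)-1-6k$. So $L\phi(x)\ge(c\exp(kr)-Ck)\phi(x)\ge0$ for a large $k$. By (a), $w\ge\phi-\exp(-9k)$.
\end{proof}

The next estimate is known for symmetric and for stable operators \cite{FR2,DRSV}.

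\begin{Lemma}\label{lem:int}
Let $0<\gamma<\sigma$. If $|w|\le Q$ in $\R^N$ and $|Lw|\le1$ in $B_1$, then $\|w\|_{C^{0,\gamma}(B_{1/2})}\le C_\gamma$.
\end{Lemma}

\begin{proof}
The density $p_1$ is the convolution of a probability measure with the density generated by the jumps in $B_1$. The latter has a smooth symbol, with derivatives $O(1+|\xi|)$ and real part at least $c|\xi|^{2s}-C$, so it is bounded in the Schwartz class. Hence $\|\nabla p_t\|_{L^1}\le Ct^{-1/2s}$ by scaling. The identity $\phi=P_1\phi-\int_0^1P_tL\phi\,dt$ now gives
\[[\phi]_{C^{0,\gamma}}\le C(\|\phi\|_\infty+\|L\phi\|_\infty),\qquad\phi\in C_c^\infty .\]

We may assume that $\gamma>2s-1$. After truncating and mollifying, we may also assume that $w\in C_c^\infty$, $|w|\le C$, and $|Lw|\le C$ in $B_{3/4}$. Fix $\vartheta=1-1/k$ with $1+\gamma\vartheta>2s$. Let $\psi$ be the $k$-th power of a cutoff between $B_{1/2}$ and $B_{3/4}$, and put $\phi=\psi w$. Writing $\delta g=g(x+y)-g(x)$, for $|y|\le1$ we have
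\[|\delta\psi|\le C\psi(x)^\vartheta|y|+C|y|^2,\qquad\psi(x)|\delta w|\le([\phi]_{C^{0,\gamma}}+C)|y|^\gamma .\]
Since $L\phi=\psi Lw+wL\psi+\int\delta\psi\,\delta w\,K(dy)$, we get $\|L\phi\|_\infty\le C(1+[\phi]_{C^{0,\gamma}})^\vartheta$. Thus $[\phi]_{C^{0,\gamma}}\le C$.
\end{proof}

The next two lemmas concern continuous functions $w$ with
\begin{equation}\label{eq:sub}
w\le Q\ \text{ in }\R^N,\qquad Lw\ge-1\ \text{ in }B_1\cap\{w>0\}.
\end{equation}
In both we remove the exterior values by subtracting a fixed smooth function $\zeta\ge0$, with $\zeta=0$ in $B_{1/2}$ and $\zeta=2(1+|x|^2)^{\beta/2}$ outside $B_{3/4}$. Note that $|L\zeta|\le C$ in $B_1$.

\begin{Lemma}\label{lem:barrier}
If $w$ satisfies \eqref{eq:sub} and $w\le0$ in $B_1\setminus H_e$, then $w\le M_0\,b_e(x\cdot e)$ in $B_{1/2}$, for a constant $M_0$.
\end{Lemma}

\begin{proof}
Let $F(t)=t/(1+t)$ and $\Theta(x)=F(b_e(x\cdot e))$. For $p,q\ge0$,
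\[F(q)-F(p)-F'(p)(q-p)=-\frac{(q-p)^2}{(1+p)^2(1+q)} .\]
This is nonpositive, and it is at most $-1/12$ when $p\le1$ and $q\ge2$. By \eqref{eq:scal}, $b_e(R)\ge2$ for a fixed $R$. Apply the identity to the values at $x$ and $x+y$ of a mollification of $b_e(x\cdot e)$, integrate in $y$, and pass to the limit. We obtain
\[L\Theta\le-\tfrac1{12}K(\{y\cdot e\ge R\})\le-c\qquad\text{in }\{0<x\cdot e<1\}.\]
The function $w-\zeta-M_0\Theta$ can be positive only in $B_{3/4}\cap H_e\cap\{w>0\}$, where it is a subsolution if $M_0$ is large. By Lemma \ref{lem:mp}(a) it is nonpositive.
\end{proof}

We will often use the following rescaled form. Let $0\le\tau\le1\le R$. If $w\le Q$, $Lw\ge-1$ in $B_{8R}\cap\{w>0\}$, and $w\le0$ in $B_{8R}\cap\{x\cdot e\le-\tau\}$, then
\begin{equation}\label{eq:barrier}
w\le C_R\,(x\cdot e+\tau)_+^{\gamma_-}\qquad\text{in }B_R .
\end{equation}

\begin{Lemma}\label{lem:thin}
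Let $w$ satisfy \eqref{eq:sub}.

(a) We have $\sup_{B_{1/2}}w\le C\|w_+\|_{L^1(B_1)}^{2s/(N+2s)}$.

(b) If $|\{w>0\}\cap B_r|\le hr^{N-1}$ for all $r\le1$, then $w(0)\le Ch^\beta$.
\end{Lemma}

\begin{proof}
(a) The function $g=w-\zeta$ satisfies $Lg\ge-C$ in $\{g>0\}\subset B_{3/4}$. Let $G$ be smooth and convex, with $0\le G'\le1$ and $G=0$ in a neighborhood of $(-\infty,0]$. For fine enough mollifications $g_\varepsilon$ we have $LG(g_\varepsilon)\ge G'(g_\varepsilon)Lg_\varepsilon\ge-C$ in $\R^N$. Hence $G(g_\varepsilon)\le P_tG(g_\varepsilon)+Ct$. In the limit,
\[g_+\le P_tg_++Ct\le Ct^{-N/2s}\|w_+\|_{L^1(B_1)}+Ct,\]
and we optimize in $t$.

(b) Let $r_0=C_1h$ with $C_1$ large, and let $M=\max\{1,\sup_{r\ge r_0}r^{-\beta}\sup_{B_r}w\}$. For $r_0\le r\le1/2$, part (a) applies to $w(2r\,\cdot)/(M(2r)^\beta)$ and gives
\[\sup_{B_r}w\le C(h/r)^{2s/(N+2s)}Mr^\beta\le\tfrac12Mr^\beta .\]
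For $r\ge1/2$ we have $\sup_{B_r}w\le2r^\beta$. So $M\le2$ and $w(0)\le2r_0^\beta$.
\end{proof}

Finally, we recall the standard reduction of \eqref{eq:obst} to \eqref{eq:v}; cf.\ \cite{Sil,CRS}.

\begin{Lemma}\label{lem:basic}
If $u$ solves \eqref{eq:obst}, then $v=u-\varphi$ satisfies \eqref{eq:v} with $f=-L\varphi$ and $C_0=C\|\varphi\|_{C^{2,1}}$.
\end{Lemma}

\begin{proof}
Let $\tilde u$ be either of the functions
\[u(\cdot+h)+\|\nabla\varphi\|_\infty|h|,\qquad\tfrac12\big(u(\cdot+h)+u(\cdot-h)\big)+\|D^2\varphi\|_\infty|h|^2 .\]
Then $L\tilde u\le0$ and $\tilde u\ge\varphi$. Lemma \ref{lem:mp}(a), applied to $u-\tilde u-\varepsilon$, gives $u\le\tilde u$. So $u$ is Lipschitz and semiconvex. Also $|\nabla f|=|L\nabla\varphi|\le C\|\varphi\|_{C^{2,1}}$.
\end{proof}

\section{Complements of convex sets}\label{sec:convex}

Let $Z$ be closed and convex with $0\in Z$, and let $d=\operatorname{dist}(\cdot,Z)$. By a \emph{solution outside $Z$} we mean a continuous $w$ with $w=0$ in $Z$ and $Lw=0$ in $\R^N\setminus Z$. The level sets of $d$ bound convex sets, so the coarea formula gives
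\begin{equation}\label{eq:layer}
|\{0<d<h\}\cap B_r(x)|\le C_Nhr^{N-1}\qquad\text{for all }x,r,h.
\end{equation}

\begin{Lemma}\label{lem:hopf}
Assume that $Z+\Sigma\subset Z$ for a cone $\Sigma$ with nonempty interior. Let $U$ be a solution outside $Z$ with $0\le U\le Q$ and $\sup_{B_1}U\ge1/4$. Then $U\ge c\,d^{\gamma_+}$ in $B_2$, where $c>0$ depends on $Z$ only through $\Sigma$.
\end{Lemma}

\begin{proof}
By Lemma \ref{lem:thin}(a), $\|U\|_{L^1(B_2)}\ge c$. By \eqref{eq:layer} there is $x_1\in B_2$ with $d(x_1)\ge c$ and $U(x_1)\ge c$. By Lemma \ref{lem:int}, $U\ge c$ in a ball of fixed radius around $x_1$.

Choose a ball $B_\varrho(p)\subset-\Sigma$. For $x\notin Z$ and $t>0$ we have $d(x+tp)\ge d(x)+\varrho t$. So any $x\in B_R$ with $d(x)\ge1/R$ is joined to $x_1$ by a path of controlled length on which $d\ge c_R$: take the polygon with vertices $x$, $x+Tp$, $x_1+Tp$, $x_1$, where $T=(R+3)/\varrho$. Using Lemma \ref{lem:mp}(b) along this path, we get
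\begin{equation}\label{eq:chain}
U\ge c_R\quad\text{in }B_R\cap\{d\ge1/R\},\qquad\text{for every }R\ge1 .
\end{equation}

Let $x_0\in B_2\setminus Z$, let $z\in B_2$ be its projection onto $Z$, and put $e=(x_0-z)/d(x_0)$. Then $d(z+4x)\ge4\,x\cdot e$. Let $b$ be a profile of $L_4$ in the direction $e$. By \eqref{eq:scal}, the set $\{2M_0b(x\cdot e)>Q(x)\}$ lies in $B_C\cap\{x\cdot e>1/C\}$. So \eqref{eq:chain} gives $C_1$ such that
\[w(x):=2M_0\big(b(x\cdot e)-C_1U(z+4x)\big)\le Q(x)\qquad\text{in }\R^N .\]
Moreover $Lw=0$ in $H_e$, for the operator $L_4$, and $w\le0$ outside $H_e$. Lemma \ref{lem:barrier} yields $C_1U(z+4x)\ge b(x\cdot e)/2$ in $B_{1/2}$. Now take $x=d(x_0)e/4$ and use \eqref{eq:scal}.
\end{proof}

\begin{Lemma}\label{lem:box}
Let $w$ and $U\ge0$ be solutions outside $Z$, with $w\le Q$ in $\R^N$ and $U\ge d^{\gamma_+}$ in $B_2$. Then $w\le CU$ in $B_1$.
\end{Lemma}

\begin{proof}
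For $M>0$ and $k\ge0$ set
\[r_k=1+2^{-k},\qquad w_k=w-M(1-2^{-k})U,\qquad m_k=\sup_{B_{r_k}}(w_k)_+ .\]
Then $m_0\le2$ and $w_k\le Q$, and $Lw_k=0$ in $\{w_k>0\}$. At a point of $B_{r_k}$ where $w_{k+1}>0$ we have $M2^{-k-1}U<m_k$, and therefore
\[0<d<h_k:=(2^{k+1}m_k/M)^{1/\gamma_+}.\]
Let $x_0\in B_{r_{k+1}}$. By \eqref{eq:layer}, Lemma \ref{lem:thin}(b) applies to $\frac13w_{k+1}(x_0+2^{-k-1}\,\cdot)$ with $h=C2^kh_k$. Hence
\[m_{k+1}\le C(2^kh_k)^\beta\le C^{k+1}(m_k/M)^{\beta/\gamma_+}.\]
Since $\beta>\gamma_+$, this forces $m_k\to0$ when $M$ is large. Thus $w\le MU$ in $B_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniq}]
We may assume that $0\in Z$ and $\beta>\gamma_+$. The recession cone $\Sigma$ of $Z$ has nonempty interior, and it is also the recession cone of every dilation of $Z$.

Suppose that $w_1,w_2$ are independent. The nonnegative functions in their span form a closed convex planar cone containing no line. We replace $w_1,w_2$ by generators of its two edges. Then neither function is bounded by a multiple of the other.

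Let $m(R)=\sup_{B_R}(w_1+w_2)$. Choose $R_j\ge j$ with
\begin{equation}\label{eq:radii}
R_j^{-\beta}m(R_j)\ge\tfrac12\sup_{R\ge j}R^{-\beta}m(R).
\end{equation}
Both functions $w_i(R_j\,\cdot)/(2m(R_j))$ are at most $Q$. Along a subsequence one of them, say the first, has supremum at least $1/4$ in $B_1$. Lemmas \ref{lem:hopf} and \ref{lem:box} give $w_2\le Cw_1$ in $B_{R_j}$, with $C$ independent of $j$. This is a contradiction.
\end{proof}

In particular, profiles are unique. By equicontinuity, if $L_j\to L$ and $e_j\to e$, the corresponding profiles converge locally uniformly. In a half-space the sign condition can be dropped.

\begin{Proposition}\label{prop:liou}
Every solution $w$ outside $\R^N\setminus H_e$ with $|w|\le CQ$ is a multiple of $b_e(x\cdot e)$.
\end{Proposition}

\begin{proof}
Suppose that $|w|\le C(1+|x|)^\mu$ with $0\le\mu\le\beta$. Apply \eqref{eq:barrier} to $\pm R^{-\mu}w(R\,\cdot)$, and then Lemma \ref{lem:int} in the balls $B_{x\cdot e}(x)$. This gives
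\[[w]_{C^{0,\gamma_-}(B_R)}\le CR^{\mu-\gamma_-}\qquad(R\ge1).\]
So $w=0$ if $\mu<\gamma_-$. Otherwise, for $h\perp e$, the difference $w(\cdot+h)-w$ is a solution with growth exponent $\mu-\gamma_-$. Hence an iterated difference of $w$ vanishes, and $j\mapsto w(x+jh)$ is a polynomial on $\mathbb Z$. Since $\beta<1$, it is constant. Thus $w$ depends only on $t=x\cdot e$, and we may take $N=1$.

By Lemma \ref{lem:barrier}, after adding a multiple of $b_e$ we have $w\ge0$ on $[0,1]$. The function $g(t)=w(t+1)-w(t)$ is nonnegative for $t\le0$ and solves $Lg=0$ for $t>0$. Lemma \ref{lem:int} with $\gamma>\beta$ gives $|g(t)|\le Ct^{\beta-\gamma}\to0$ as $t\to\infty$. By Lemma \ref{lem:mp}(a), applied to $-g-\varepsilon$, we get $g\ge0$. So $w\ge0$ everywhere, and Theorem \ref{thm:uniq} applies.
\end{proof}

For open sets $D_j$, we write $D_j\to H_e$ if every compact subset of $H_e$ is eventually contained in $D_j$, and every compact subset of $H_{-e}$ is eventually disjoint from $D_j$.

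\begin{Lemma}\label{lem:comp}
Let $L_j\to L$ and $D_j\to H_e$, and let $W_j$ be continuous with $|W_j|\le Q$. Assume that for every $R$
\[\|L_jW_j\|_{L^\infty(D_j\cap B_R)}+\sup_{B_R\setminus D_j}|W_j|\to0 .\]
Then a subsequence of $W_j$ converges locally uniformly to a multiple of $b_e(x\cdot e)$.
\end{Lemma}

\begin{proof}
Fix $R\ge1$ and $\tau\in(0,1)$. For large $j$, \eqref{eq:barrier} applies to $\pm W_j-\tau$ and gives $|W_j|\le\tau+C_R(x\cdot e+\tau)_+^{\gamma_-}$ in $B_R$. Together with Lemma \ref{lem:int}, this gives locally uniform convergence to a function as in Proposition \ref{prop:liou}.
\end{proof}

\begin{Lemma}\label{lem:exp}
Let $\alpha\in(0,1)$ and $0<\alpha'<\min\{\alpha\gamma_-,\beta-\gamma_+\}$. Let $D\subset B_1$ be open, with
\[B_1\cap\{x\cdot e>|x|^{1+\alpha}\}\subset D\subset\{x\cdot e>-|x|^{1+\alpha}\}.\]
Let $w$ be continuous, with $|w|\le Q$, $|Lw|\le1$ in $D$, and $w=0$ in $B_1\setminus D$. Then there is $\kappa$ with $|\kappa|\le C$ such that
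\[|w(x)-\kappa b_e(x\cdot e)|\le Cb_e(|x|)\,|x|^{\alpha'}\qquad\text{in }B_1,\]
where $C$ depends also on $\alpha$ and $\alpha'$.
\end{Lemma}

\begin{proof}
Write $b=b_e$, $V(x)=b(x\cdot e)$, $m(r)=b(r)r^{\alpha'}$ and $C_1=1+C_*$. We claim that for each $\rho\in(0,1)$ there is $\bar r\in(0,1)$, independent of $L,e,D,w$, with the following property. If $r\le\bar r$, $M\ge1$, $|\kappa|\le M$ and
\begin{equation}\label{eq:ind}
|w-\kappa V|\le Mm(r)Q(\cdot/r)\qquad\text{in }\R^N,
\end{equation}
then there is $\kappa'$ with $|\kappa'-\kappa|\le Mr^{\alpha'}$ and $|w-\kappa'V|\le C_1\rho^\beta Mm(r)Q(\cdot/\rho r)$.

Take a sequence of counterexamples with $r\to0$, omitting the index, along which $e$ and $L_r$ converge. Put
\[W=\frac{(w-\kappa V)(r\,\cdot)}{Mm(r)},\qquad D'=B_{1/r}\cap\{x\cdot e>r^\alpha|x|^{1+\alpha}\}.\]
Then $|W|\le Q$, and $|L_rW|\le r^{2s}/m(r)\to0$ in $D'$. The function $w(r\,\cdot)/(Mb(r))$ is bounded by $CQ$, and \eqref{eq:barrier} applies to it with $\tau=C_Rr^\alpha$. So it is $O(r^{\alpha\gamma_-})$ in $B_R\setminus D'$. The same is true of $V(r\,\cdot)/b(r)$. Therefore $|W|\le C_Rr^{\alpha\gamma_--\alpha'}\to0$ in $B_R\setminus D'$.

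By Lemma \ref{lem:comp} and the convergence of profiles, $W-qV(r\,\cdot)/b(r)\to0$ in $B_1$ for some number $q$. Evaluating at $e$ gives $|q|\le1$. This difference is also bounded by $C_1Q$, so eventually it is bounded by $C_1\max\{\rho,|x|\}^\beta$. Thus $\kappa'=\kappa+qMr^{\alpha'}$ has the required properties, and the claim follows.

Since $\beta>\gamma_++\alpha'$, we can fix $\rho$ with $C_1\rho^\beta m(r)\le m(\rho r)$ for all $r$. Reduce $\bar r$ so that $\sum_k(\rho^k\bar r)^{\alpha'}\le1$. Now \eqref{eq:ind} holds with $r=\bar r$, $\kappa=0$ and $M=1/m(\bar r)\le C$. By induction it holds at each $r_k=\rho^k\bar r$, with constants $\kappa_k$ such that $|\kappa_{k+1}-\kappa_k|\le Mr_k^{\alpha'}$. We take $\kappa=\lim\kappa_k$.
\end{proof}

\section{Proof of the main results}\label{sec:main}

Blow-ups may grow too fast for $Lv$ to be defined, so, as in \cite{CRS}, we work with increments. For $\eta\ge0$, let $\cS(\eta)$ be the set of pairs $(L,v)$ with $v\ge0$, $|\nabla v|$ bounded by a multiple of $Q$, $D^2v\ge-\eta\,\mathrm{Id}$, and
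\begin{equation}\label{eq:incr}
L\big(v(\cdot+h)-v\big)\le\eta|h|\quad\text{in }\{v>0\},\qquad\text{for all }h\in\R^N .
\end{equation}
Letting $h\to0$ gives $|L\partial_ev|\le\eta$ in $\{v>0\}$ for $|e|=1$. Solutions of \eqref{eq:v} belong to $\cS(C_0)$. If $(L,v)\in\cS(\eta)$, $r\le1$ and $M>0$, then
\begin{equation}\label{eq:resc}
\big(L_r,\ v(z+r\,\cdot)/(rM)\big)\in\cS(\eta r^\sigma/M).
\end{equation}
If $(L_j,v_j)\in\cS(\eta_j)$ with $\eta_j\to0$, $v_j(0)=0$ and $|\nabla v_j|\le CQ$, then a subsequence converges locally uniformly to an element of $\cS(0)$.

\begin{Lemma}\label{lem:C1}
If $(L,v)\in\cS(\eta)$, then $v\in C^1(\R^N)$. The convergence just described therefore holds in $C^1_{\rm loc}$.
\end{Lemma}

\begin{proof}
Differentiable convex functions are $C^1$, and their gradients converge locally uniformly when the limit is differentiable. So it suffices to prove that $v$ is differentiable. In $\{v>0\}$ this follows from Lemma \ref{lem:int}.

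Let $v(z)=0$. By semiconvexity, $v(z+r\,\cdot)/r$ converges to a convex, $1$-homogeneous $v_0\ge0$, and $(L_0,v_0)\in\cS(0)$ for some $L_0$. We must show that $v_0=0$. Otherwise, let $M=v_0(e)>0$ be its maximum on $\mathbb S^{N-1}$. Then $|\nabla v_0|\le M$ and $v_0\ge Mx\cdot e$. The function $U=M-\partial_ev_0\ge0$ solves $L_0U=0$ in $H_e$, is continuous there, and vanishes at $e$.

For a.e.\ $x$ we have $x\cdot\nabla v_0=v_0\ge0$. Hence, if $x\cdot e\le-1/2$,
\[M/2\le(\nabla v_0-Me)\cdot x\le|x|\sqrt{2MU(x)}.\]
Let $\psi$ be a cutoff between $B_{1/4}(e)$ and $B_{1/2}(e)$. By \eqref{eq:jumps}, in the direction $-e$ with $r=2$,
\[L_0(\psi U)(x)=-\int\big((1-\psi)U\big)(x+y)K_0(dy)\le-c<0\qquad\text{in }B_{1/8}(e).\]
By Lemma \ref{lem:mp}(a), $\psi U$ lies above a small bump function centered at $e$. This contradicts $U(e)=0$.
\end{proof}

\begin{Proposition}\label{prop:class}
Let $(L,v)\in\cS(0)$, with $v(0)=0$ and $v\not\equiv0$. Then $\nabla v=\kappa\,b_e(x\cdot e-t)\,e$ for some $e\in\mathbb S^{N-1}$, $\kappa>0$ and $t\ge0$.
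\end{Proposition}

\begin{proof}
The set $Z=\{v=0\}$ is convex, and the derivatives of $v$ are solutions outside $Z$. Let $\Sigma=\bigcap_{R>0}Z/R$ be its recession cone.

Suppose that $\Sigma$ has nonempty interior. By convexity, $\partial_pv\ge0$ for all $p\in-\Sigma$, and these directions span $\R^N$. Theorem \ref{thm:uniq} gives $\nabla v=we$ with $w\ge0$ and $e\in\mathbb S^{N-1}$. So $Z=\{x\cdot e\le t\}$ with $t\ge0$, and a second use of Theorem \ref{thm:uniq} identifies $w$.

Suppose now that $\Sigma$ has empty interior, so that $|\Sigma|=0$. Choose $R_j$ as in \eqref{eq:radii}, with $m(R)=\sup_{B_R}|\nabla v|$. The functions $v(R_j\,\cdot)/(R_jm(R_j))$ converge to some $\bar v$, with $(\bar L,\bar v)\in\cS(0)$, $\nabla\bar v(0)=0$ and $\sup_{B_1}|\nabla\bar v|=1$. Their zero sets shrink to $\Sigma$, so
\[g_h:=\bar L\big(\bar v(\cdot+h)-\bar v\big)\le0\qquad\text{in }\R^N\setminus\Sigma.\]

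We claim that the distribution $g_h$ belongs to $L^1_{\rm loc}(\R^N)$. The drift and the jumps outside $B_1$ contribute a locally bounded function. For $|y|\le1$, the function $\bar v(x+y)-\bar v(x)-y\cdot\nabla\bar v(x)$ is nonnegative, and its integral against any test function is $O(|y|^2)$. Tonelli's theorem now proves the claim.

So $g_h\le0$ a.e. Since $g_h=-g_{-h}(\cdot+h)$, we get $g_h=0$ in $\R^N$. Lemma \ref{lem:int}, used in large balls with $\gamma>\beta$, shows that $\bar v(\cdot+h)-\bar v$ is constant for every $h$. Then $\nabla\bar v\equiv\nabla\bar v(0)=0$, a contradiction.
\end{proof}

\begin{Lemma}\label{lem:flat}
Let $c_0>0$, and let $(L_j,v_j)\in\cS(\eta_j)$, with $\eta_j\to0$, satisfy
\begin{equation}\label{eq:norm}
0\in\partial\{v_j>0\},\qquad|\nabla v_j|\le Q,\qquad\sup_{B_1}|\nabla v_j|\ge c_0 .
\end{equation}
Then, along a subsequence, $L_j\to L$, $\nabla v_j\to\kappa b_e(x\cdot e)e$ locally uniformly with $\kappa\in[c_0,1]$, and $\{v_j>0\}\to H_e$.
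\end{Lemma}

\begin{proof}
The limit is as in Proposition \ref{prop:class}. Let $x_0\cdot e=t-8\tau$ with $\tau>0$. It suffices to show that $v_j=0$ in $B_\tau(x_0)$ for large $j$, as this also forces $t=0$.

Let $\bar v_j$ be the average of $v_j(\cdot+h)$ against a smooth probability density supported in $\{|h-\tau e|<\tau/2\}$. Let $\psi$ be a cutoff between $B_{3\tau}(x_0)$ and $B_{4\tau}(x_0)$. Then $\psi v_j\to0$ uniformly and $\psi\bar v_j\to0$ in $C^2$. The functions $g_j=\bar v_j-v_j$ are bounded by $CQ$. Their locally uniform limit is nonnegative, and it is at least $\kappa\tau/2$ on $\{x\cdot e\ge t+1\}$. Averaging \eqref{eq:incr} and using \eqref{eq:ell}, we find for large $j$
\[L_j(\psi v_j)\ge-2\tau\eta_j+L_j(\psi\bar v_j)+\int\big((1-\psi)g_j\big)(\cdot+y)K_j(dy)\ge c>0\]
in $B_{2\tau}(x_0)\cap\{v_j>0\}$, with $c$ independent of $j$.

Let $\phi$ be a cutoff between $B_\tau(x_0)$ and $B_{2\tau}(x_0)$, and fix $\varepsilon>0$ with $\varepsilon|L_j\phi|\le c$. For large $j$, Lemma \ref{lem:mp}(a) applies to $\psi v_j-\varepsilon(1-\phi)$. Hence $v_j=0$ in $B_\tau(x_0)$.
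\end{proof}

Let $\Pi_e$ be the orthogonal projection onto $e^\perp$. For unit vectors, $\|\Pi_e-\Pi_{e'}\|=|\Pi_ee'|$.

\begin{Lemma}\label{lem:tilt}
Let $c_0,\rho\in(0,1)$ and $C_1=1+2/c_0$. There is $\eta>0$ with the following property. If $\varepsilon\in(0,1]$, $(L,v)\in\cS(\eta\varepsilon)$ satisfies \eqref{eq:norm}, and $|\Pi_e\nabla v|\le\varepsilon Q$, then for some $e'\in\mathbb S^{N-1}$
\[|\Pi_{e'}\nabla v(x)|\le C_1\varepsilon\max\{\rho,|x|\}^\beta\qquad\text{in }\R^N .\]
\end{Lemma}

\begin{proof}
Take counterexamples $L_j,v_j,e_j,\varepsilon_j$ with $\eta_j\to0$, and let $e,\kappa$ be given by Lemma \ref{lem:flat}. We reach a contradiction if we find $e_j'$ such that $|\Pi_{e'_j}\nabla v_j|$ is at most $C_1\varepsilon_jQ$ in $\R^N$ and is $o(\varepsilon_j)$ in $B_1$. Evaluating the hypothesis at $x=e$ gives $|\Pi_{e_j}e|\le\varepsilon_j/c_0+o(1)$. So if $\varepsilon_j$ stays away from zero, we can take $e_j'=e$.

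If $\varepsilon_j\to0$, then $e_j\to e$ after changing signs. Lemma \ref{lem:comp} applies to the components of $W_j=\Pi_{e_j}\nabla v_j/\varepsilon_j$, with $D_j=\{v_j>0\}$. Hence $W_j-p\,\partial_{e_j}v_j\to0$ locally uniformly, for a vector $p$ with $|p|\le1/c_0$. Since
\[\nabla v_j=(\partial_{e_j}v_j)(e_j+\varepsilon_jp)+\varepsilon_j(W_j-p\,\partial_{e_j}v_j),\]
we can take $e_j'$ parallel to $e_j+\varepsilon_jp$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We normalize $C_0=1$ and fix $0<\alpha<\alpha_1<\beta-\gamma_+$. By Lemma \ref{lem:C1}, $v\in C^1$. For $z\in\Gamma$ put
\[S(z,r)=\max_{\overline B_r(z)}|\nabla v|,\qquad\theta(z,r)=\max_{R\ge r}\frac{S(z,R)}{R^\beta},\qquad v_{z,r}=\frac{v(z+r\,\cdot)}{r^{1+\beta}\theta(z,r)} .\]
The function $\theta$ is positive, continuous and nonincreasing in $r$, while $r^\beta\theta$ is nondecreasing and at most $1$. We have $|\nabla v_{z,r}|\le Q$, and $(L_r,v_{z,r})\in\cS(1/\theta(z,r))$ for $r\le1$ by \eqref{eq:resc}.

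Let $A>1$ be a large constant, fixed in Steps 1 and 2. If $\theta(z,\cdot)\le A$, then $S(z,r)\le Ar^\beta$, which gives the bound in (ii). Otherwise we call $z$ \emph{regular}, and we let $r_z<1$ be the largest $r$ with $\theta(z,r)=A$.

\step1 There is $c_0>0$, independent of $A$, such that at regular points
\begin{equation}\label{eq:growth}
S(z,r)\ge c_0r^\beta\theta(z,r),\qquad\theta(z,r)\ge c_0A(r_z/r)^{\alpha_1}\qquad(r\le r_z).
\end{equation}
Call $r\le r_z$ a \emph{record} if $S(z,r)=r^\beta\theta(z,r)$. By maximality, $r_z$ is a record. Fix $\rho_0$ with $\rho_0^{-\alpha_1}>2$ and $C_*^{-1}\rho_0^{\gamma_+}>\rho_0^{\beta-\alpha_1}$. If $A$ is large, Lemma \ref{lem:flat} and \eqref{eq:scal} show that every record satisfies $S(z,\rho_0r)\ge\rho_0^{\beta-\alpha_1}S(z,r)$. Hence
\[\theta(z,\rho_0r)\ge\rho_0^{-\alpha_1}\theta(z,r)>\theta(z,r/2).\]
The maximum defining $\theta(z,\rho_0r)$ is therefore attained at some $r'\in[\rho_0r,r/2]$. This $r'$ is a record, and $\theta(z,r')\ge(r/r')^{\alpha_1}\theta(z,r)$. Iterating, and using monotonicity between consecutive records, we get \eqref{eq:growth} with $c_0=\rho_0^\beta$.

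\step2 At each regular point there is a unit vector $\nu(z)$, defined up to sign, with
\begin{equation}\label{eq:tilt}
|\Pi_{\nu(z)}\nabla v|\le C(r/r_z)^\alpha S(z,r)\qquad\text{in }\overline B_r(z),\quad r\le r_z .
\end{equation}
Take $C_1$ from Lemma \ref{lem:tilt} and fix $\rho$ with $C_1\le\rho^{\alpha-\alpha_1}$. Take $\eta$ from that lemma and require $A\ge1/\eta$. With $r_k=\rho^kr_z$, there are unit vectors $e_k$ such that
\[|\Pi_{e_k}\nabla v(x)|\le C_1^kA\max\{r_k,|x-z|\}^\beta\qquad\text{in }\R^N .\]
Indeed, any $e_0$ will do. For the inductive step, apply Lemma \ref{lem:tilt} to $v_{z,r_k}$ with $\varepsilon=\min\{1,C_1^kA/\theta(z,r_k)\}$, noting that $1/\theta(z,r_k)\le\varepsilon/A$.

By \eqref{eq:growth}, the bound \eqref{eq:tilt} holds with $e_k$ in place of $\nu(z)$ for $r_{k+1}\le r\le r_k$. Evaluating where $|\nabla v|$ is largest in $\overline B_{r_{k+1}}(z)$, we get $\|\Pi_{e_k}-\Pi_{e_{k+1}}\|\le C\rho^{k\alpha}$. So the projections converge, and \eqref{eq:tilt} follows.

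\step3 We show that $\Gamma$ is $C^{1,\alpha}$ near a regular point $z$. By \eqref{eq:growth}, $\theta(z,\ell)\ge4A$ for $\ell=cr_z$. If $z'\in\Gamma\cap B_\ell(z)$, then $\theta(z',2\ell)\ge2^{-\beta}\theta(z,\ell)>A$. So $z'$ is regular and $r_{z'}\ge2\ell$.

Let $z',z''\in\Gamma\cap B_{\ell/2}(z)$ and $r=|z'-z''|$. By \eqref{eq:growth}, $S(z'',2r)\le S(z',3r)\le CS(z',r)$. We use \eqref{eq:tilt} for $(z',r)$ and for $(z'',2r)$, at the point where $|\nabla v|$ is largest in $\overline B_r(z')$. This gives
\begin{equation}\label{eq:normals}
\|\Pi_{\nu(z')}-\Pi_{\nu(z'')}\|\le C(|z'-z''|/r_z)^\alpha .
\end{equation}
Next, for every $\tau>0$ there is $c_\tau>0$ with the following property. If $z'$ is regular and $r\le c_\tau r_{z'}$, then, for one choice of the sign of $\nu(z')$, in $B_r(z')$ we have
\begin{equation}\label{eq:flat}
v>0\ \text{ if }(x-z')\cdot\nu(z')>\tau r,\qquad v=0\ \text{ if }(x-z')\cdot\nu(z')<-\tau r .
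\end{equation}
Indeed, by \eqref{eq:growth}, Lemma \ref{lem:flat} applies to any sequence of rescalings $v_{z',r}$, of any solutions, with $r/r_{z'}\to0$. By \eqref{eq:tilt}, the limit direction is $\pm\lim\nu(z')$.

Take $\tau=1/100$ and $\ell_1=cr_z$ with $c$ small. By \eqref{eq:normals} and \eqref{eq:flat}, any $z',z''\in\Gamma\cap B_{\ell_1}(z)$ satisfy $|(z''-z')\cdot\nu(z)|\le|z''-z'|/10$. Orient $\nu=\nu(z)$ so that \eqref{eq:flat} holds in $B_{\ell_1}(z)$. Then each chord of $B_{\ell_1}(z)$ that is parallel to $\nu$ and meets $B_{\ell_1/2}(z)$ crosses $\Gamma$ exactly once. So $\{v>0\}$ is a Lipschitz epigraph in $B_{\ell_1/2}(z)$. Letting $\tau\to0$ in \eqref{eq:flat}, the graph is differentiable at each of its points $z'$, with normal $\pm\nu(z')$. By \eqref{eq:normals} it is $C^{1,\alpha}$, with seminorm at most $Cr_z^{-\alpha}$.

\step4 We prove the expansion in (i). Let $b=b_\nu$. For $\ell_2=cr_z$ with $c$ small, Step 3 allows us to apply Lemma \ref{lem:exp} to the partial derivatives of $v_{z,\ell_2}$. Since $\theta(z,\ell_2)\le C$ and $\ell_2^\beta\le Cb(\ell_2)$, we obtain a vector $p$ with $|p|\le C$ and
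\begin{equation}\label{eq:exp}
|\nabla v(z+x)-b(x\cdot\nu)\,p|\le Cb(|x|)\,(|x|/\ell_2)^{\alpha'}\qquad(|x|\le\ell_2).
\end{equation}
By \eqref{eq:tilt}, $p=\kappa\nu$. Since $v\ge0=v(z)$, we have $\kappa\ge0$.

To see that $\kappa>0$, let $q(r)=S(z,r)/b(r)$. Along any sequence $r\to0$, Lemma \ref{lem:flat} gives a subsequence on which $\nabla v_{z,r}\to\kappa'\bar b(x\cdot\nu)\nu$, where $\kappa'>0$ and $\bar b$ is the profile of $\lim L_r$. Also $b(r\,\cdot)/b(r)\to\bar b$. Hence $q(r/2)/q(r)\to1$ as $r\to0$. This is incompatible with $q(r)=O(r^{\alpha'})$, which \eqref{eq:exp} would give if $\kappa=0$.

At a regular point we therefore have $\sup_{B_r(z)}v\ge c_zr^{1+\gamma_+}$ for small $r$. So (i) and (ii) exclude each other, and the set of regular points does not depend on the choice of $\alpha$, $\alpha_1$ and $\beta$. This proves the dichotomy for all the stated exponents.

\step5 It remains to estimate the modulus of continuity. Here we take $C_*,\gamma_\pm$ from Lemma \ref{lem:profile}. The function $\omega$ also satisfies \eqref{eq:scal}. We have
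\begin{equation}\label{eq:final}
S(z,r)\le C\omega(r)\qquad\text{for all }z\in\Gamma,\ r>0 .
\end{equation}
For $r\ge1$ this is trivial. If $z$ is regular and $r\le\ell_2$, it follows from \eqref{eq:exp}. In all other cases $S(z,r)\le Cr^\beta\le C\omega(r)$.

We conclude as in \cite[Section 3]{AR}. It suffices to consider $x,y$ with $v(x)>0$ and $|x-y|<1/2$. Let $d=\min\{1,\operatorname{dist}(x,\Gamma)\}$. If $d\le2|x-y|$, then \eqref{eq:final} bounds both $|\nabla v(x)|$ and $|\nabla v(y)|$ by $C\omega(|x-y|)$. Otherwise, the function $w=\partial_iv(x+d\,\cdot)/\omega(d)$ satisfies $|w|\le CQ$, and $|L_dw|\le d^{2s}/\omega(d)\le C$ in $B_1$. Lemma \ref{lem:int} gives
\[|\nabla v(x)-\nabla v(y)|\le C\omega(d)\big(|x-y|/d\big)^\beta\le C\omega(|x-y|).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
The upper bound on $\Psi$ gives $\int\min\{|y|^2,r^2\}K\le Cr^{2-2s}$. Since $K$ is even,
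\[\lambda R^{-2s}\le\Psi(e/R)\le CR^{-2}r^{2-2s}+4K(\{y\cdot e\ge r\}).\]
Taking $R/r$ large, we obtain \eqref{eq:ell} with a smaller $\lambda$.

For a symmetric process, the renewal function satisfies, up to a constant factor,
\[\tau\int_0^\infty\exp(-\tau t)\,b_e(t)\,dt=\exp\Big(-\frac1\pi\int_0^\infty\frac{\log\Psi(\tau\xi e)}{1+\xi^2}\,d\xi\Big),\qquad\tau>0;\]
see \cite[Section 4]{KMR}. The right-hand side is comparable to $\tau^{-s}$. The left-hand side is comparable to $b_e(1/\tau)$, because $b_e$ is nondecreasing and subadditive. So $b_e(t)\asymp t^s$ uniformly in $e$, and Theorem \ref{thm:main} applies with $\gamma_\pm=s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stable}]
The projection $Y$ of the process onto $e$ is strictly stable of index $2s$. Its descending ladder height process is stable of index $2s\,\mathbb P(Y_1<0)$, and by Zolotarev's formula this index equals $s+\frac1\pi\arg\Psi(e)$; see \cite[Chapter VIII]{Be}. Hence $b_e(t)=t_+^{\gamma(e)}$, in agreement with the boundary exponent of \cite{DRSV}.
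\end{proof}

\begin{Remark}\label{rem:sharp}
In Theorem \ref{thm:sym} and Corollary \ref{cor:stable} the best exponents satisfy $\gamma_-+\gamma_+=2s$, so $1+\gamma_->2s$. Fix $e$ and a cutoff $\phi$ between $B_1$ and $B_2$, and let
\[v(x)=\phi(x)\int_0^{x\cdot e}b_e(t)\,dt .\]
Then $v$ is Lipschitz and semiconvex, and $Lv$ is continuous. By the product rule, $L\nabla v-\phi\,L[b_e(x\cdot e)]\,e$ is bounded. So $Lv$ is Lipschitz in $\overline{H_e}$, and $\partial_eLv\ge-C$ in $H_{-e}$. Thus \eqref{eq:v} holds with $f=Lv$ in $\overline{H_e}$ and $f(x-te)=Lv(x)+Ct$ for $x\in\partial H_e$, $t>0$. Since $\nabla v=b_e(x\cdot e)e$ in $B_1$, the exponents $s$ and $\gamma_L$ cannot be improved for \eqref{eq:v}.
\end{Remark}

\end{document}
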